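\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\dist{\operatorname{dist}}
\newcommand\osc{\operatorname{osc}}

\begin{document}

\title[Accessibility and exponential mixing]{Accessibility, nonzero exponents and exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^2$ volume preserving partially hyperbolic diffeomorphisms that are accessible and center bunched. If the center is two dimensional and no Lyapunov exponent of the volume vanishes, we prove that correlations of H\"older observables decay exponentially. No domination inside the center is required, and nothing is assumed about the other invariant measures. The conclusion extends to centers of any dimension if the center exponents are small, in a sense that involves their gap at zero, or if the expanding and contracting directions are continuous. The proof studies the measures that almost satisfy Pesin's entropy formula, by testing them against divergences along the strong foliations.
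\end{abstract}
\maketitle

\section{Introduction}
Pugh and Shub identified accessibility as the mechanism behind the ergodicity of conservative partially hyperbolic systems \cite{PS}. Burns and Wilkinson \cite{BW} then proved that every $C^2$, volume preserving, accessible and center bunched diffeomorphism has the Kolmogorov property, and is therefore mixing. Their argument gives no rate. Exponential rates have been obtained under hypotheses that force the center to behave hyperbolically, for example when it is mostly contracting \cite{D1}, or nonuniformly expanding with exponential tails \cite{AL}. Such hypotheses concern every unstable leaf, or a speed of convergence, and so they ask for much more than the non-vanishing of the Lyapunov exponents.

It is natural to ask whether the Burns--Wilkinson hypotheses, together with nonzero exponents for the volume, already imply exponential mixing. When the center is one dimensional, J.~Yang proved that they do \cite[Theorem A]{Y2}, because either the map or its inverse then has mostly expanding center \cite{Y1}.

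In higher dimension the center exponents may have both signs. The Oseledets splitting is in general only measurable, and the expansion accumulated by an orbit can be undone after a near tangency. For random surface diffeomorphisms, DeWitt and Dolgopyat \cite{DD} overcame this by assuming expansion on average. The work closest to ours is that of Carrasco, Obata, Saghin and Yang \cite{COSY}. They treat partially hyperbolic diffeomorphisms with a two dimensional, non dominated center. Assuming a form of expansion on average and a condition on the center Jacobian, they construct finitely many SRB measures and prove strong positive recurrence, hence exponential mixing up to a period.

Here we answer the above question affirmatively for all two dimensional centers. In the conservative, accessible, center bunched setting, this replaces the hypotheses of \cite{COSY} by the non-vanishing of the exponents of a single measure. We also answer it for centers of arbitrary dimension under either of two additional conditions, one of which allows for non dominated splittings. We do not settle the remaining cases in center dimension three or more, and we say nothing on the rate of mixing when an exponent vanishes.

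By a theorem of Buzzi, Crovisier and Sarig \cite{BCS}, it suffices to show that the ergodic measures which almost satisfy Pesin's formula give definite mass to one Pesin block. As in their paper, this follows once we know that such measures converge to the volume, together with their exponents. The convergence of the measures comes from the fact, already exploited in \cite{Y1}, that for a conservative map Pesin's formula reads the same for the map and for its inverse. Thus any limit is smooth along both strong foliations, and accessibility then forces it to be the volume. The convergence of the exponents can fail only because of vectors that grow slowly along almost every orbit of a strong unstable leaf. We show that these vectors form a continuous subbundle, which can be divided out as in the work of Furstenberg and Kifer on random matrices \cite{FK}.

Section \ref{sec:result} states the main result (Theorem \ref{thm:main}) and introduces the test functions. Section \ref{sec:entropy} proves the entropy inequality on which the rest depends. Sections \ref{sec:balanced} and \ref{sec:exponents} establish the convergence of the measures and of the exponents, respectively, and Section \ref{sec:spr} deduces strong positive recurrence. Appendix \ref{app:hol} constructs the linear holonomies and Appendix \ref{app:balls} collects the geometric estimates.

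{\bf Notation.} The letter $C$ stands for a positive constant, which may change from line to line. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$. For a positive function $\rho$ on $M$ we set $\rho_n=\prod_{j=0}^{n-1}\rho\circ f^j$, and $S_n$ denotes Birkhoff sums. Vectors and subspaces at nearby points are compared by parallel transport.

\section{The result}\label{sec:result}

\subsection{The map}\label{sec:map}
Let $M$ be a closed connected Riemannian manifold, $m$ a probability measure with smooth positive density, and $f\in\operatorname{Diff}^2(M)$ a map preserving $m$. We assume that $f$ is \emph{partially hyperbolic}. That is, there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into continuous bundles of dimensions $s,c,u\ge1$, and positive continuous functions $\nu,\hat\nu<1$ and $\gamma,\hat\gamma$, such that for unit vectors $v^*\in E^*$
\begin{equation}\label{eq:ph}
\|Dfv^s\|<\nu<\gamma<\|Dfv^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Dfv^u\|.
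\end{equation}
We also assume that $f$ is \emph{center bunched},
\begin{equation}\label{eq:bunch}
\max\{\nu,\hat\nu\}<\gamma\hat\gamma,
\end{equation}
and \emph{accessible}: any two points are joined by finitely many arcs, each contained in a leaf of one of the strong foliations $W^s,W^u$. These assumptions stand throughout the paper. By \cite{BW}, $m$ is mixing.

We write $d_u$ for the distance in an unstable leaf and $W^u_R(x)$ for the open ball of radius $R$ in the leaf. Riemannian volume on a leaf is denoted by $dy$, or by $|\cdot|$. The same notation applies to stable leaves. We put $J^u=|\det Df|_{E^u}|$, $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$.

All the inequalities are strict, so we may take the four functions smooth. We may also choose the metric so that the three bundles are almost orthogonal, and hence $\|Df|_{E^{cs}}\|<\hat\gamma^{-1}$ and $\|(Df|_{E^{cu}})^{-1}\|<\gamma^{-1}$. Finally, we multiply the metric by a large constant. Then, in normal coordinates on balls of radius $100$, the metric is almost Euclidean and the bundles are almost constant. In particular $d_u\le 2d$ when $d_u\le10$, and likewise for $d_s$. Moreover, \eqref{eq:ph} persists when the functions and the derivative are evaluated at different points of such a ball.

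\subsection{Foliations}
The strong foliations are absolutely continuous: a Borel set is $m$-null if and only if, for $m$-almost every $x$, it has zero volume in $W^u(x)$. We will need the following further properties.

\begin{lem}\label{lem:hol}
There exists $\theta\in(0,1]$, depending only on the functions in \eqref{eq:ph} and on a bound for $\|Df^{\pm1}\|$, for which the following holds.
\begin{enumerate}
\item The three bundles are $\theta$-H\"older. If $d(p,q)$ is small, each point of $W^u_1(p)$ lies within $Cd(p,q)^\theta$ of $W^u_2(q)$.
\item For $*\in\{s,u\}$ and $y\in W^*(x)$ there are linear maps $H^*_{x,y}:E^c_x\to E^c_y$, with $H^*_{x,x}$ the identity, such that
\[
H^*_{y,z}H^*_{x,y}=H^*_{x,z},\qquad Df\circ H^*_{x,y}=H^*_{fx,fy}\circ Df .
\]
They depend on $(x,y)$ in a $\theta$-H\"older way on $\{y\in W^*_{10}(x)\}$.
\end{enumerate}
\end{lem}
Part (1) is classical, see \cite{PSW}. Holonomies as in (2) are constructed in \cite{ASV,Sa}. Since we use their H\"older continuity, we give a proof in Appendix \ref{app:hol}. We set
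\begin{equation}\label{eq:kappa}
\kappa=\theta^2\int_M|\log\nu|\,dm .
\end{equation}

\subsection{Decay of correlations}
The exponents of $m$ along $E^s$ and $E^u$ are nonzero. Our last hypothesis is that the same holds along $E^c$: counted with multiplicity, the center exponents are
\begin{equation}\label{eq:hyp}
\lambda_1\ge\dots\ge\lambda_k>0>\lambda_{k+1}\ge\dots\ge\lambda_c
\end{equation}
for some $0\le k\le c$. Let $E^c=E^+\oplus E^-$ be the corresponding measurable splitting, with $\dim E^+=k$, and let $\Sigma=\sum_{i=1}^c|\lambda_i|$.

\begin{thm}\label{thm:main}
Let $f$ be a $C^2$, volume preserving, accessible, center bunched partially hyperbolic diffeomorphism satisfying \eqref{eq:hyp}. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\dim E^c=2$;
\item[(b)] $E^+$ and $E^-$ coincide almost everywhere with continuous bundles (for instance, $k\in\{0,c\}$);
\item[(c)] $0<k<c$ and $\Sigma^2<\kappa\,(\lambda_k-\lambda_{k+1})$.
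\end{itemize}
Then for each $\alpha\in(0,1]$ there are $C>0$ and $\sigma\in(0,1)$ such that, for all $\vf,\psi\in C^\alpha(M)$ and $n\ge0$,
\begin{equation}\label{eq:decay}
\left|\int \vf\cdot\psi\circ f^n\,dm-\int\vf\,dm\int\psi\,dm\right|\le C\sigma^n\|\vf\|_{C^\alpha}\|\psi\|_{C^\alpha}.
\end{equation}
Moreover, H\"older observables satisfy the almost sure invariance principle, and in particular the central limit theorem (possibly with zero variance).
\end{thm}
\begin{proof}
Propositions \ref{prop:measures} and \ref{prop:exponents} show that ergodic measures which almost satisfy Pesin's formula are close to $m$, and so is the sum of their $k$ largest center exponents. Lemma \ref{lem:block} deduces that they charge a fixed Pesin block. The theorem is derived from this at the end of Section \ref{sec:spr}.
\end{proof}

Here are two consequences. The first uses a known criterion for nonzero exponents, see \cite{AV,ASV,Ma}.

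\begin{cor}\label{cor:periodic}
Let $f$ be as in Section \ref{sec:map}, with $c=2$, and suppose that its center exponents add up to zero. Suppose also that $f$ has a periodic point $p$ whose center eigenvalues have different moduli, and a periodic point $q$ whose center eigenvalues are neither real nor purely imaginary. Then \eqref{eq:decay} holds.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} we need only exclude that both center exponents vanish. In that case, the invariance principle of \cite{ASV} provides a continuous family of probability measures on the fibers $\bP E^c_x$, invariant under $Df$, $H^s$ and $H^u$. By accessibility their supports all have the same cardinality. But the support has at most two points at $p$, and at least three at $q$.
\end{proof}

For example, let $g$ be an area preserving surface diffeomorphism with two periodic points of the above types, such as a standard map with small nonzero parameter. Let $B$ be a sufficiently hyperbolic symplectic toral automorphism. Then \emph{every} accessible $C^2$ symplectic diffeomorphism that is $C^1$ close to $B\times g$ mixes exponentially. The next statement concerns centers of any dimension.

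\begin{cor}
Let $f_0$ be a partially hyperbolic diffeomorphism preserving $m$ and acting isometrically on $E^c$, and let $Q\ge1$. There is a $C^1$ neighborhood of $f_0$ in which \eqref{eq:decay} holds for every accessible $C^2$ diffeomorphism that preserves $m$ and satisfies $0<\max_i|\lambda_i|\le Q\min_i|\lambda_i|$.
\end{cor}
\begin{proof}
Near $f_0$, condition \eqref{eq:bunch} holds, $\kappa$ is bounded away from zero and $\Sigma$ is as small as we like. If $0<k<c$, then $\Sigma^2\le cQ\Sigma(\lambda_k-\lambda_{k+1})$, so (c) holds. Otherwise (b) holds.
\end{proof}

\subsection{Test functions}\label{sec:test}
We must work both on $M$ and on projective bundles over it. Let $\cE\to M$ be a continuous vector bundle with a continuous norm, and let $A$ be a continuous automorphism of $\cE$ covering $f$. Assume that $A$ has unstable holonomies $H^u$ as in Lemma \ref{lem:hol}(2), with continuity in place of H\"older continuity. Let $X=\bP\cE$ and let $F:X\to X$ be the induced map. For the trivial line bundle, $(X,F)=(M,f)$. We always denote by $x$ the base point of $\xi\in X$, and for $y\in W^u(x)$ we write $\xi_y=H^u_{x,y}\xi$.

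For $y\in W^u(x)$ define
\[
\Delta(x,y)=\prod_{j\ge1}\frac{J^u(f^{-j}x)}{J^u(f^{-j}y)},\qquad \omega_x(dy)=\Delta(x,y)\,dy .
\]
Then $\Delta(x,y)\Delta(y,z)=\Delta(x,z)$ and $f_*\omega_x=J^u(x)^{-1}\omega_{fx}$. Our \emph{test functions} are the continuous functions on $X$ given, for $R\in\bN$ and $g\in C^0(X)$, by
\[
D_Rg(\xi)=\int_{W^u(x)}(R-d_u(x,y))_+\,\Delta(x,y)^{1/2}\,[g(\xi_y)-g(\xi)]\,dy .
\]
They play the role of divergences along the leaves. Indeed, the product $\Delta(x,y)\Delta(y,z)^{1/2}$ equals $\Delta(x,y)^{1/2}\Delta(x,z)^{1/2}$, which is symmetric in $y,z$. So $D_R$ acts on each leaf as a symmetric operator with respect to $\omega_x$. Moving it onto a continuous compactly supported function $\Psi$ on the leaf, we obtain
\begin{equation}\label{eq:parts}
\left|\int\Psi(y)\,D_Rg(\xi_y)\,\omega_x(dy)\right|\le C_R\|g\|_\infty\int\osc\big(\Psi,W^u_R(y)\big)\,\omega_x(dy).
\end{equation}

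\subsection{Balanced measures}
\begin{defin}
A probability measure $\hat\mu$ on $X$ is $u$-balanced if every test function has zero integral. A probability measure on $M$ is $s$-balanced if it is $u$-balanced for $f^{-1}$.
\end{defin}
The identities $\int D_Rg\,d\hat\mu=0$ express the equality of two finite measures, so they extend to bounded Borel functions $g$. Taking for $g$ the indicator of a Borel set $B\subset X$, and using the identities for $R$ and for $R+1$, we find
\begin{equation}\label{eq:balance}
\hat\mu(B)\asymp\int_X\big|\{y\in W^u_R(x):\xi_y\in B\}\big|\,\hat\mu(d\xi),
\end{equation}
with constants that depend on $R$ but not on $B$.

\section{An entropy inequality}\label{sec:entropy}
For an ergodic measure $\mu$, let $\Pi(\mu)$ be the sum of its positive Lyapunov exponents minus its entropy $h(\mu)$. Ruelle's inequality says that $\Pi(\mu)\ge0$, and Pesin's formula that $\Pi(m)=0$. Since $f$ preserves $m$, the function $\log|\det Df|$ is a continuous coboundary, and the exponents of every $\mu$ add up to zero. Consequently, \emph{$\Pi(\mu)$ has the same value for $f$ and for $f^{-1}$}.

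We are going to show that measures with small $\Pi$ have almost balanced lifts. For $X=M$, this is a form of the upper semicontinuity of the unstable entropy \cite{Y1} and of the large deviation bounds in \cite{D2,CYZ}. Since $X$ has no smooth structure, we give a direct proof. For $\phi\in C^0(X)$ put
\[
Z_n(\phi)=\sup_{\xi\in X}\int_{W^u_1(x)}e^{S_n\phi(\xi_y)}\,dy,\qquad P(\phi)=\limsup_{n\to\infty}\frac1n\log Z_n(\phi).
\]
Let $V_n(y,r)=f^{-n}W^u_r(f^ny)$. On $V_n(y,1)$ the Jacobian $J^u_n$ has bounded distortion. Also, by uniform continuity, the oscillation of $z\mapsto S_n\phi(\xi_z)$ on this set is $o(n)$, uniformly in $\xi$ and $y$.

\begin{lem}\label{lem:pressure}
For each test function $\vf$ and each $\eta>0$ there is $t>0$ such that $P(t\vf)\le\eta t$.
\end{lem}
\begin{proof}
Write $\vf=D_Rg$, fix $\xi$, and let $\vf^{(i)}(y)=\vf(F^i\xi_y)$ and $\psi(y)=(2-d_u(x,y))_+$. For $0\le i<j$, apply \eqref{eq:parts} on the leaf of $f^jx$ with $\Psi=(\psi\vf^{(i)})\circ f^{-j}$, and pull back by $f^j$. This gives
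\[
\left|\int\psi\,\vf^{(i)}\vf^{(j)}\,d\omega_x\right|\le C\int\osc\big(\psi\vf^{(i)},V_j(y,R)\big)\,\omega_x(dy).
\]
The last integrand vanishes outside $W^u_{R+2}(x)$. Both $V_j(y,R)$ and its image under $f^i$ have diameter at most $2R\|\hat\nu\|_\infty^{j-i}$. So the right hand side tends to zero as $j-i\to\infty$, uniformly in $\xi$ and $i$. It follows that
\[
\sup_\xi\int_{W^u_1(x)}|S_N\vf(\xi_y)|^2\,dy=o(N^2).
\]
By Chebyshev's inequality, for each fixed $T>0$ we have, as $N\to\infty$,
\begin{equation}\label{eq:ZN}
Z_N(T\vf/N)\le C_0e^{\eta T/2}+o(1),\qquad C_0=\sup_x|W^u_1(x)|.
\end{equation}

Now let $t=T/N$. Choose points $y_i\in W^u_1(x)$ whose images under $f^N$ form a maximal $1$-separated subset of $f^NW^u_1(x)$ for $d_u$. The sets $U_i=V_N(y_i,1)\subset W^u_2(x)$ cover $W^u_1(x)$ with bounded overlap. Changing variables by $f^N$,
\[
\int_{U_i}e^{tS_{N+n}\vf(\xi_y)}dy\le Ce^{t\,o(N)}Z_n(t\vf)\int_{U_i}e^{tS_N\vf(\xi_y)}dy .
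\]
Summing over $i$, and covering $W^u_2(x)$ by boundedly many unit balls, we get
\[
Z_{N+n}(t\vf)\le C_1e^{t\,o(N)}Z_N(t\vf)Z_n(t\vf),
\]
where $C_1$ does not depend on $T$, $N$ or $n$. First choose $T$ with $e^{\eta T/2}>2C_0C_1$, and then $N$ large. By \eqref{eq:ZN} the factor in front of $Z_n(t\vf)$ is at most $e^{\eta T}$. Hence $P(t\vf)\le\eta T/N$.
\end{proof}

Let $\ell(\xi)=\log\|A|_\xi\|$, a continuous function on $X$.

\begin{prop}\label{prop:lift}
Every ergodic measure $\mu$ has an $F$-invariant lift $\hat\mu$ such that $\int\ell\,d\hat\mu$ is the top Lyapunov exponent of $(A,\mu)$ and
\begin{equation}\label{eq:entropy}
\int\phi\,d\hat\mu\le\Pi(\mu)+P(\phi)\qquad\text{for all }\phi\in C^0(X).
\end{equation}
If $\Pi(\mu_j)\to0$, every accumulation point of the lifts $\hat\mu_j$ is $u$-balanced.
\end{prop}
\begin{proof}
Take a measurable partition subordinate to $W^u$, with atoms of leaf diameter less than $1/2$, and let $\mu_x$ be the conditional measures. We use two results of Ledrappier and Young \cite[Section 7]{LY}. First, there is a number $h^u$ such that
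\[
\lim_{r\to0}\liminf_{n\to\infty}-\frac1n\log\mu_y(V_n(y,r))=h^u\qquad\text{for $\mu$-almost every }y.
\]
Second, $h(\mu)-h^u$ is at most the sum of the positive center exponents of $\mu$. The leaves are uniformly expanded, so the above $\liminf$ does not depend on $r$. With $\lambda^u=\int\log J^u\,d\mu$ and $\Pi=\Pi(\mu)$, the second result reads $\lambda^u-h^u\le\Pi$.

Fix a typical $x$, any $\xi$ over $x$, and $\phi\in C^0(X)$. We claim that
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac1nS_n\phi(\xi_y)\le\Pi+P(\phi)\qquad\text{for $\mu_x$-almost every }y .
\end{equation}
Given $\delta>0$, let $G_n$ be the set of $y$ in the atom of $x$ such that
\[
\mu_x(V_n(y,1))\le e^{-n(h^u-\delta)},\quad J^u_n(y)\le e^{n(\lambda^u+\delta)},\quad S_n\phi(\xi_y)\ge n(\Pi+P(\phi)+3\delta).
\]
Choose $y_i\in G_n$ whose images form a maximal $1$-separated subset of $f^nG_n$. The sets $V_n(y_i,1)$ cover $G_n$, while the sets $V_n(y_i,1/2)$ are disjoint and lie in $W^u_1(x)$. Moreover,
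\[
\begin{split}
\mu_x(V_n(y_i,1))&\le Ce^{n(\Pi+2\delta)}|V_n(y_i,1/2)|\\
&\le e^{-n(P(\phi)+\delta)+o(n)}\int_{V_n(y_i,1/2)}e^{S_n\phi(\xi_y)}dy .
\end{split}
\]
Summing over $i$ gives $\mu_x(G_n)\le e^{-n\delta+o(n)}$. Thus almost every $y$ belongs to only finitely many $G_n$. Almost every $y$ also satisfies the first two conditions defining $G_n$ for all large $n$. Hence the third eventually fails, and \eqref{eq:limsup} follows.

Now take lines $\xi^1,\xi^2,\dots$ generated by a basis of $\cE_x$. Choose $y$ which is Birkhoff generic and Oseledets regular for $\mu$, and which satisfies \eqref{eq:limsup} for all these lines and for a countable dense set of $\phi$. The lines $\xi^i_y$ span $\cE_y$, so one of them grows at the top rate. Let $\hat\mu$ be an accumulation point of the empirical measures of its orbit. Both sides of \eqref{eq:entropy} are continuous in $\phi$, so $\hat\mu$ has the required properties.

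Finally, let $\vf$ be a test function, $\eta>0$, and $t$ as in Lemma \ref{lem:pressure}. Then $\int\vf\,d\hat\mu_j\le\Pi(\mu_j)/t+\eta$. So $\vf$ has nonpositive integral for any accumulation point of the $\hat\mu_j$, and the same applies to $-\vf$.
\end{proof}

\section{On the balanced measures}\label{sec:balanced}
To compare the mass of small balls at different points we use sets that are thin in the unstable direction. They are a variant of the juliennes of \cite{PS,BW}, and the three step comparison below follows the scheme of those papers. The differences are that the measure may be singular and that no center foliation, true or fake, is needed.

Call \emph{weight} a smooth function $\rho$ such that
\begin{equation}\label{eq:weight}
\max\{1,\|Df|_{E^{cs}}\|\}<\rho<\hat\nu^{-1}.
\end{equation}
Given a weight, we define
\[
Q_n(x,r)=\{z: d(f^jz,f^jx)\le r\rho_j(x),\ 0\le j\le n\},\qquad v_n(x,r)=\frac{(r\rho_n(x))^u}{J^u_n(x)} .
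\]
The next two lemmata are proved in Appendix \ref{app:balls}.

\begin{lem}\label{lem:uballs}
For each weight there is $r_0>0$ such that, whenever $r\rho_n(x)\le r_0$:
\begin{enumerate}
\item if $z\in Q_n(x,r)\cup W^s_1(x)$, then $\rho_j(z)\asymp\rho_j(x)$ and $J^u_j(z)\asymp J^u_j(x)$ for $j\le n$;
\item $|W^u_3(z)\cap Q_n(x,r)|\le Cv_n(x,r)$ for every $z$;
\item $|W^u_1(z)\cap Q_n(x,r)|\ge C^{-1}v_n(x,r)$ if $d(z,x)\le r/8$.
\end{enumerate}
The constants depend only on the map and on the weight.
\end{lem}

By \eqref{eq:bunch} there are weights with $\rho<\gamma/\nu$.

\begin{lem}\label{lem:sballs}
For each weight with $\rho<\gamma/\nu$ there are $\delta\in(0,1)$ and $L\ge1$ with the following property. Let $y\in W^s_\delta(x)$, let $r$ be small, and let $n$ be the first integer with $\nu_n(x)/\gamma_n(x)\le r$. Then
\[
|W^s_1(z)\cap Q_n(x,Lr)|\ge C^{-1}r^s\qquad\text{for all }z\in Q_n(y,r).
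\]
In addition, $r\rho_n(x)\to0$ as $r\to0$, uniformly in $x$.
\end{lem}

\begin{prop}\label{prop:measures}
If $\mu_j$ are ergodic and $\Pi(\mu_j)\to0$, then $\mu_j\to m$.
\end{prop}
\begin{proof}
Let $\mu$ be an accumulation point. Proposition \ref{prop:lift}, applied with $X=M$ to $f$ and to $f^{-1}$, shows that $\mu$ is both $u$-balanced and $s$-balanced. We will use \eqref{eq:balance} as follows. Suppose that $B,B'\subset M$ satisfy
\[
|W^u_1(p)\cap B|\le a\,|W^u_2(p)\cap B'|\qquad\text{for all }p\in M .
\]
Then $\mu(B)\le Ca\mu(B')$. The same holds with stable leaves.

Let $x,y,r,n$ be as in Lemma \ref{lem:sballs}, with $r$ so small that Lemma \ref{lem:uballs} applies to $Q_n(y,r)$ and to $Q_n(x,Lr)$. Put $v=v_n(y,r)$, so that $v\asymp v_n(x,Lr)$.

If $W^u_1(p)$ meets $B(y,r/8)$, the intersection has volume at most $Cr^u$. In that case $|W^u_2(p)\cap Q_n(y,r)|\ge C^{-1}v$ by Lemma \ref{lem:uballs}(3). Thus
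\[
\mu(B(y,r/8))\le Cr^uv^{-1}\mu(Q_n(y,r)).
\]
If $W^s_1(p)$ meets $Q_n(y,r)$, the intersection has volume at most $Cr^s$. So Lemma \ref{lem:sballs} gives
\[
\mu(Q_n(y,r))\le C\mu(Q_n(x,Lr)).
\]
If $W^u_1(p)$ meets $Q_n(x,Lr)$, the intersection has volume at most $Cv$ by Lemma \ref{lem:uballs}(2), while $|W^u_2(p)\cap B(x,2Lr)|\ge C^{-1}r^u$. Thus
\[
\mu(Q_n(x,Lr))\le Cvr^{-u}\mu(B(x,2Lr)).
\]
Altogether, $\mu(B(y,r/8))\le C\mu(B(x,2Lr))$ for all small $r$.

It follows that the set
\[
\Big\{x\in M:\ \limsup_{r\to0}r^{-\dim M}\mu(B(x,r))<\infty\Big\}
\]
is a union of stable leaves. The same argument for $f^{-1}$ shows that it is a union of unstable leaves. By the Lebesgue differentiation theorem it is not empty, so by accessibility it is all of $M$. The singular part of a measure is carried by the points where this $\limsup$ is infinite. Hence $\mu\ll m$, and $\mu=m$ because $m$ is ergodic.
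\end{proof}

\section{On the center exponents}\label{sec:exponents}
So far \eqref{eq:hyp} has not been used. We now assume the hypotheses of Theorem \ref{thm:main}, and in this section also $0<k<c$. Let $\cE=\bigwedge^kE^c$, with the automorphism $A$ and the holonomies induced from $E^c$. For an ergodic measure $\mu$, the top exponent $\Lambda(\mu)$ of $A$ is the sum of the $k$ largest center exponents. For every $x\in M$ define the subspace
\[
\cS(x)=\Big\{w\in\cE_x:\ \limsup_{n\to\infty}\frac1n\log\|A^nw\|<\Lambda(m)\Big\}.
\]
It is invariant under $A$ and $H^s$. At the Oseledets regular points of $m$,
\[
\cE_x=\cL(x)\oplus\cS(x),\qquad \cL={\textstyle\bigwedge^k}E^+,\qquad \cS=E^-\wedge{\textstyle\bigwedge^{k-1}}E^c .
\]
The line $\cL$ is characterized by its rate of backward contraction. Hence $H^u_{x,y}\cL(x)=\cL(y)$ when $x$ and $y$ are regular points in the same unstable leaf.

The vectors that are slow along almost all of a leaf form the subspace
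\[
\cK(x)=\{w\in\cE_x:\ H^u_{x,y}w\in\cS(y)\text{ for almost every }y\in W^u(x)\}.
\]
It depends measurably on $x$ and is invariant under $A$ and $H^u$. So its dimension is almost everywhere constant. By absolute continuity, $\cK\subset\cS$ almost everywhere.

\begin{lem}\label{lem:K}
In cases (a) and (c), there is a set of full volume such that $H^s_{z,x}\cK(z)=\cK(x)$ whenever $x$ and $z$ belong to this set and to the same stable leaf.
\end{lem}
\begin{proof}
In case (a) the space $\cS$ is almost everywhere a line. So either $\cK=0$ or $\cK=\cS$ almost everywhere, and we are done.

Assume (c). The idea is that, if $\cK$ were not invariant under $H^s$, it would be rough along stable leaves, whereas its definition forces it to be rather regular. Put $\Gamma=\lambda_k-\lambda_{k+1}$ and fix $\ve\in(0,|\lambda_{k+1}|)$ with
\begin{equation}\label{eq:eps}
\Sigma^2<\kappa(\Gamma-2\ve).
\end{equation}
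We may replace $f$ by $f^N$, $\nu$ by $\nu_N$ and $\ve$ by $N\ve$. This changes neither \eqref{eq:eps}, nor $\cK$, nor the holonomies, and we keep the same $\theta$. By the subadditive ergodic theorem, $N^{-1}\int\log^+\|Df^N|_{E^{cs}}\|\,dm\to\lambda_1$. So we may assume that there is a weight with $\int\log\rho\,dm<\lambda_1+\ve$. We use this weight in the definition of $Q_n$.

\smallskip
\emph{Step 1: a large part of a unit plaque determines $\cK$.}
Define $\cK_1(x)$ like $\cK(x)$, with $W^u_1(x)$ in place of $W^u(x)$. Since $W^u_1(fx)\subset fW^u_1(x)$, we have $A\cK_1(x)\subset\cK_1(fx)$. The dimensions of the two sides have the same integral, so equality holds almost everywhere. Thus $\cK_1(x)=A^n\cK_1(f^{-n}x)$ for all $n$. The sets $f^nW^u_1(f^{-n}x)$ exhaust the leaf, whence $\cK_1=\cK$ almost everywhere.

Therefore, for almost every $p$, the seminorm $w\mapsto\int_{W^u_1(p)}\dist(H^u_{p,y}w,\cS(y))\,dy$ has kernel $\cK(p)$. For some $a>0$ it is at least $a\dist(w,\cK(p))$, for all $p$ in a set $\Omega_1$ with $m(\Omega_1)>3/4$. On the other hand, the integrand is almost everywhere at most $C\dist(w,\cK(p))$. So there is $b>0$ such that, if $p\in\Omega_1$, $Y\subset W^u_1(p)$ and $|W^u_1(p)\setminus Y|\le b$, then
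\begin{equation}\label{eq:determine}
\dist(w,\cK(p))\le C\sup_{y\in Y}\dist(H^u_{p,y}w,\cS(y))\qquad\text{for all }w\in\cE_p .
\end{equation}

\smallskip
\emph{Step 2: regularity of $E^-$.}
For $l\in\bN$ let $\cR_l$ be the set of regular points $y$ at which $\cK(y)\subset\cS(y)$, the angle between $E^+(y)$ and $E^-(y)$ is at least $1/l$, and, for all $t\ge0$,
\[
\rho_t(y)\le le^{(\lambda_1+\ve)t},\quad \|Df^t|_{E^-(y)}\|\le le^{(\lambda_{k+1}+\ve)t},\quad \|(Df^t|_{E^+(y)})^{-1}\|\le le^{-(\lambda_k-\ve)t}.
\]
These sets increase to a set of full volume. Let $t\in\bN$ be large and $r=e^{-\Sigma t}$. Since $\Sigma\ge\lambda_1-\lambda_{k+1}$, for $y\in\cR_l$ we have
\begin{equation}\label{eq:small}
r\rho_t(y)\le le^{(\lambda_{k+1}+\ve)t},
\end{equation}
which tends to zero with $t$. Set $\beta=\theta(\Gamma-2\ve)/\Sigma$, and note that $\beta\le\theta$. We claim that
\begin{equation}\label{eq:Sreg}
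\dist(\cS(y),\cS(y'))\le C_l\,r^{\beta}\qquad\text{if }y,y'\in\cR_l\text{ and }y'\in Q_t(y,r).
\end{equation}
Let $I_j:E^c_{f^jy'}\to E^c_{f^jy}$ be parallel transport followed by the projection along $E^s\oplus E^u$. This projection commutes with $Df$, and $f$ is $C^2$, so $\|Df\,I_j-I_{j+1}Df\|\le Cr\rho_j(y)$ for $j<t$. For a unit vector $e\in E^-(y')$, a telescoping sum then gives
\[
\|Df^tI_0e-I_tDf^te\|\le C\sum_{j<t}\frac{\rho_t(y)}{\rho_{j+1}(y)}\,r\rho_j(y)\|Df^je\|\le C_l\,r\rho_t(y).
\]
With \eqref{eq:small} this yields $\|Df^tI_0e\|\le C_le^{(\lambda_{k+1}+\ve)t}$. Hence the component of $I_0e$ along $E^+(y)$ is at most $C_le^{-(\Gamma-2\ve)t}\le C_lr^\beta$. Also, $I_0e$ is within $Cr^\theta$ of $e$. So $E^-(y')$ is within $C_lr^\beta$ of $E^-(y)$, and \eqref{eq:Sreg} follows from the expression of $\cS$ in terms of $E^-$ and $E^c$.

\smallskip
\emph{Step 3: matching two nearby leaves.}
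Let $b'>0$ be a small number, to be fixed shortly. By absolute continuity we can choose $l$ so that
\[
\Omega=\{p\in\Omega_1:\ |W^u_3(p)\setminus\cR_l|\le b'\}
\]
has measure greater than $1/2$. Let $p,q\in\Omega$, with $q\in W^s_1(p)$ and $d(p,q)$ small and nonzero. By Lemma \ref{lem:hol}(1) there is $t\in\bN$ such that $r=e^{-\Sigma t}\asymp d(p,q)^\theta$ and each point of $W^u_1(p)$ is within $r/8$ of $W^u_2(q)$. By \eqref{eq:small} and Lemma \ref{lem:uballs}(3),
\[
|W^u_3(q)\cap Q_t(y,r)|\ge C^{-1}v_t(y,r)\qquad\text{for }y\in W^u_1(p)\cap\cR_l .
\]
Let $Y_0$ be the set of such $y$ for which $W^u_3(q)\cap Q_t(y,r)\cap\cR_l$ has zero volume. Then
\[
|Y_0|\le C\int_{W^u_3(q)\setminus\cR_l}\int_{Y_0}\frac{\mathbf 1_{Q_t(y,r)}(y')}{v_t(y,r)}\,dy\,dy' .
\]
If $y'\in Q_t(y,r)$, Lemma \ref{lem:uballs}(1) shows that $y\in Q_t(y',Cr)$ and $v_t(y,r)\asymp v_t(y',Cr)$. By Lemma \ref{lem:uballs}(2) the inner integral is therefore bounded, and $|Y_0|\le C_2b'$. The constant $C_2$ does not depend on $l$, which affects only how small $d(p,q)$ must be. We fix $b'=b/(1+C_2)$. Then \eqref{eq:determine} applies to $Y=(W^u_1(p)\cap\cR_l)\setminus Y_0$.

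Let $w\in\cK(q)$ be a unit vector and $y\in Y$. Pick $y'\in W^u_3(q)\cap Q_t(y,r)\cap\cR_l$. Then $H^u_{q,y'}w\in\cK(y')\subset\cS(y')$, and by Lemma \ref{lem:hol}(2) this vector is within $Cr^\theta$ of $H^u_{p,y}H^s_{q,p}w$. Combining this with \eqref{eq:Sreg} and \eqref{eq:determine}, we obtain
\begin{equation}\label{eq:Kreg}
\dist(H^s_{q,p}w,\cK(p))\le C_l\,d(p,q)^{\theta\beta}\|w\|\qquad\text{for all }w\in\cK(q).
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Let $x,z$ lie in the same stable leaf, and suppose that both are Oseledets regular and Birkhoff typical for $\log\nu$ and $\mathbf 1_\Omega$. As $m(\Omega)>1/2$, there are infinitely many $n$ for which both $f^nx$ and $f^nz$ belong to $\Omega$. Let $w\in H^s_{z,x}\cK(z)$ be a unit vector. At these times, \eqref{eq:Kreg} and \eqref{eq:kappa} give
\[
\dist(A^nw,\cK(f^nx))\le e^{-n\kappa(\Gamma-2\ve)/\Sigma+o(n)}\|A^nw\|.
\]
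The largest and smallest exponents of $A$ differ by at most $\Sigma$. Pulling back by $A^n$, we get
\[
\dist(w,\cK(x))\le e^{n\Sigma-n\kappa(\Gamma-2\ve)/\Sigma+o(n)},
\]
which tends to zero by \eqref{eq:eps}. Thus $H^s_{z,x}\cK(z)\subset\cK(x)$. Exchanging $x$ and $z$ gives equality.
\end{proof}

We now invoke a theorem of Avila, Santamaria and Viana \cite[Theorem D]{ASV}. Over a map as in Section \ref{sec:map}, consider a continuous bundle with compact metrizable fiber and continuous stable and unstable holonomies. If a measurable section is invariant under both holonomies on a set of full volume, then it coincides almost everywhere with a continuous section that is invariant under both holonomies everywhere.

We apply this to a Grassmannian bundle of $\cE$. In cases (a) and (c) we find that $\cK$ coincides almost everywhere with a continuous subbundle $\overline\cK$, possibly zero, which is invariant under $H^u$. By continuity, $\overline\cK$ is also invariant under $A$.

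\begin{prop}\label{prop:exponents}
If $\mu_j$ are ergodic and $\Pi(\mu_j)\to0$, then $\Lambda(\mu_j)\to\Lambda(m)$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:measures}, $\mu_j\to m$. Since $\Lambda(\mu)=\inf_n\frac1n\int\log\|A^n\|\,d\mu$, we have $\limsup\Lambda(\mu_j)\le\Lambda(m)$. It remains to prove the lower bound. In case (b), using the continuous version of $E^+$,
\[
\Lambda(\mu_j)\ge\int\log|\det Df|_{E^+}|\,d\mu_j\longrightarrow\Lambda(m).
\]

In cases (a) and (c), apply Proposition \ref{prop:lift} to the quotient $\cE'=\cE/\overline\cK$. The top exponent of the quotient is at most that of $\cE$, so the lifts satisfy $\int\ell\,d\hat\mu_j\le\Lambda(\mu_j)$. It thus suffices to show that $\int\ell\,d\hat\mu=\Lambda(m)$ for every accumulation point $\hat\mu$. Such a measure is invariant, is $u$-balanced, and projects to $m$.

Let $\cR$ be the set of regular points at which $\overline\cK=\cK\subset\cS$. Over $\cR$ we have $\cE'=\cL'\oplus\cS'$, where $\cL'$ and $\cS'$ are the images of $\cL$ and $\cS$. The exponent of $\cL'$ is $\Lambda(m)$ and those of $\cS'$ are smaller. So the angle between $\cL'$ and the iterates of any line not in $\cS'$ tends to zero. By Poincar\'e recurrence, $\hat\mu$ is carried by
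\[
B=\{\xi:\ x\in\cR,\text{ and }\xi=\cL'(x)\text{ or }\xi\subset\cS'(x)\}.
\]
Apply \eqref{eq:balance}, for every $R$, to the complement of $B$. For $\hat\mu$-almost every $\xi\in B$ we find that $\xi_y\in B$ for almost every $y\in W^u(x)$. Suppose that such a $\xi$ differs from $\cL'(x)$. Since $\cL'$ is invariant under $H^u$, we then have $\xi_y\subset\cS'(y)$ for almost every $y$. This means that any $w\in\cE_x$ representing $\xi$ belongs to $\cK(x)=\overline\cK(x)$, which is absurd. Hence $\hat\mu$ is carried by the graph of $\cL'$, and $\int\ell\,d\hat\mu=\Lambda(m)$.
\end{proof}

\begin{rem}
Conditions (a), (b) and (c) are used only to obtain Proposition \ref{prop:exponents}. In particular, the conclusion of Theorem \ref{thm:main} holds whenever that of Lemma \ref{lem:K} does. We do not know whether the latter is always true.
\end{rem}

\section{On the recurrence to Pesin blocks}\label{sec:spr}
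We recall what we need from \cite[Sections 1.2, 1.4 and 1.6]{BCS}. A \emph{$(\chi,\ve)$-Pesin block} is a set $\cB$ for which there are a constant $K$ and splittings $TM=\mathbf E^-\oplus\mathbf E^+$ over $\bigcup_nf^n\cB$ such that, for all $x\in\cB$, $n\in\bZ$ and $t\ge0$,
\begin{equation}\label{eq:block}
\max\big\{\|Df^t|_{\mathbf E^-(f^nx)}\|,\ \|Df^{-t}|_{\mathbf E^+(f^nx)}\|\big\}\le Ke^{-\chi t+\ve|n|}.
\end{equation}
Below, $\mathbf E^-$ and $\mathbf E^+$ are always the sums of the Oseledets spaces with negative and positive exponents.

Every ergodic hyperbolic measure is carried by an invariant Borel set, called its \emph{Borel homoclinic class}. All ergodic measures on one class are hyperbolic and have the same unstable dimension. Let $\phi=-\log|\det Df|_{\mathbf E^+}|$ be the geometric potential, and let $P_*$ be the supremum of $h(\mu)+\int\phi\,d\mu$ over the invariant measures on the class. The class is \emph{strongly positively recurrent} for $\phi$ if there is $\chi>0$ with the following property. For each $\ve>0$ there are a Borel $(\chi,\ve)$-Pesin block $\cB$ and numbers $P_0<P_*$, $\tau>0$ such that $\mu(\cB)>\tau$ for every ergodic $\mu$ on the class with $h(\mu)+\int\phi\,d\mu>P_0$.

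\begin{thm}[{\cite[Theorem G]{BCS}}]\label{thm:BCS}
Suppose that a Borel homoclinic class of a $C^{2}$ diffeomorphism of a closed manifold is strongly positively recurrent for the geometric potential. Then exactly one measure on the class attains $P_*$. It is isomorphic to the product of a Bernoulli scheme and a cyclic permutation of $p$ points, where $p$ is the period of the class. H\"older observables satisfy the almost sure invariance principle and, if $p=1$, exponential decay of correlations.
\end{thm}

In the next lemma $3\chi$ is the smallest absolute value of a Lyapunov exponent of $m$.

\begin{lem}\label{lem:block}
Assume the hypotheses of Theorem \ref{thm:main}. For each $\ve>0$ there are a Borel $(\chi,\ve)$-Pesin block $\cB$ and $\Pi_0>0$ such that $\mu(\cB)>1/2$ for every ergodic $\mu$ with $\Pi(\mu)<\Pi_0$ that has $k$ positive and $c-k$ negative center exponents.
\end{lem}
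\begin{proof}
Let $e^\varpi=\max\|Df^{\pm1}\|$ and choose $\eta>0$ with $40\eta(\varpi+2\chi)\le\min\{\ve,\chi\}$. Consider the Oseledets regular points without zero exponents, and among them the set $G$ of those that satisfy
\begin{equation}\label{eq:G}
\|Df^N|_{\mathbf E^-(x)}\|<e^{-2\chi N}\quad\text{and}\quad\|Df^{-N}|_{\mathbf E^+(x)}\|<e^{-2\chi N}.
\end{equation}
Fix $N$ such that $m(G)>1-\eta$. Let $\cB$ be the set of $x\in G$ such that, for all $l\ge1$ and both signs,
\[
\#\{0\le i<l:\ f^{\pm iN}x\notin G\}\le20\eta l .
\]
Let $x\in\cB$, and cut the orbit segments in \eqref{eq:block} at the multiples of $N$. Each complete piece contributes a factor at most $e^{-2\chi N}$ if it starts in $G$, and at most $e^{\varpi N}$ otherwise. So the left hand side of \eqref{eq:block} is at most
\[
C_N\,e^{-2\chi t}\,e^{40\eta(\varpi+2\chi)(|n|+t)}\le C_Ne^{-\chi t+\ve|n|}.
\]
Hence $\cB$ is a $(\chi,\ve)$-Pesin block. Since $20\eta<1$, the condition for $l=1$ already forces $x\in G$. The maximal ergodic inequality for $f^{\pm N}$ therefore gives $\mu(\cB)\ge1-\mu(M\setminus G)/(10\eta)$ for every invariant $\mu$.

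It now suffices to prove that $\mu_j(G)>1-3\eta$ for large $j$, whenever the $\mu_j$ are ergodic, have the prescribed signs of the exponents, and satisfy $\Pi(\mu_j)\to0$. Each condition in \eqref{eq:G} defines an open subset of a Grassmannian bundle. So it is enough to show that the distributions of $(x,\mathbf E^+(x))$ and of $(x,\mathbf E^-(x))$ under $\mu_j$ converge to their distributions under $m$.

If $k\in\{0,c\}$, both spaces are sums of bundles of the partially hyperbolic splitting, and Proposition \ref{prop:measures} applies. Let $0<k<c$. Lift $\mu_j$ to the bundle of $k$-planes in $E^c$ by means of $\mathbf E^+\cap E^c$. The continuous function $V\mapsto\log|\det Df|_V|$ has integral $\Lambda(\mu_j)$ for this lift. By Propositions \ref{prop:measures} and \ref{prop:exponents}, any accumulation point is an invariant lift of $m$ for which the integral is $\Lambda(m)$. As in the proof of Proposition \ref{prop:exponents}, an invariant lift is carried by the planes $V$ with $\bigwedge^kV=\cL$ or $\bigwedge^kV\subset\cS$. The latter grow at a rate smaller than $\Lambda(m)$, so they have measure zero. Thus the accumulation point is carried by the graph of $E^+$, and adding the continuous bundle $E^u$ proves the claim for $\mathbf E^+$.

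The sum of all the center exponents is the integral of a continuous function. So the sum of the negative center exponents of $\mu_j$ converges as well, and the same argument for $f^{-1}$ treats $\mathbf E^-$.
\end{proof}

We can now complete the proof of Theorem \ref{thm:main}. Consider the Borel homoclinic class of $m$. Its ergodic measures have $k$ positive and $c-k$ negative center exponents, and they satisfy $h(\mu)+\int\phi\,d\mu=-\Pi(\mu)$. Hence $P_*=0$, and $m$ attains this value. Lemma \ref{lem:block} says that the class is strongly positively recurrent for $\phi$, with $P_0=-\Pi_0$ and $\tau=1/2$. So Theorem \ref{thm:BCS} applies to $m$. Since $m$ is mixing, $p=1$, and the result follows.

\appendix
\section{Holonomies}\label{app:hol}
\begin{proof}[Proof of Lemma \ref{lem:hol}(2)]
We treat stable leaves. It suffices to construct the maps for nearby points of a leaf, since equivariance then extends them to the whole leaf. Let $\tau_{x,y}$ be parallel transport along the short geodesic, let $\pi^s,\pi^c,\pi^u$ be the projections of the splitting, and let $d_0=d_s(x,y)$. Since $f$ is $C^2$,
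\[\|Df_y\,\tau_{x,y}-\tau_{fx,fy}Df_x\|\le Cd(x,y).
\]
For $a,b\in\{s,c,u\}$ put
\[
T^{ab}_n=(Df^n_y)^{-1}\pi^a\tau_{f^nx,f^ny}Df^n_x\big|_{E^b}.
\]
The projections commute with $Df$, and $d_s(f^nx,f^ny)\le\nu_n(x)d_0$. Therefore
\begin{equation}\label{eq:tele}
\|T^{ab}_{n+1}-T^{ab}_n\|\le Cd_0\,\nu_n(x)\,\|(Df^n_y|_{E^a})^{-1}\|\,\|Df^n_x|_{E^b}\|.
\end{equation}
For $a=b=c$ the right hand side is at most $Cd_0\nu_n/(\gamma_n\hat\gamma_n)$, which decays exponentially by \eqref{eq:bunch}. We set $H^s_{x,y}=\lim_nT^{cc}_n$. Equivariance is immediate.

If $E^a$ dominates $E^b$, then $T^{ab}_n\to0$, and summing \eqref{eq:tele} gives $\|\pi^a\tau_{x,y}|_{E^b}\|\le Cd_0$. We use this for $(a,b)=(c,s)$ and $(u,c)$. For three points of a leaf at mutual distances at most $d_0$ we obtain, on $E^c_x$,
\[
\pi^c\tau_{y,z}\,\pi^c\tau_{x,y}-\pi^c\tau_{x,z}=-\pi^c\tau_{y,z}(\pi^s+\pi^u)\tau_{x,y}+O(d_0)=O(d_0).
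\]
Apply this to the $n$-th iterates of the three points and conjugate by $Df^n$. The error is $O(\nu_n/(\gamma_n\hat\gamma_n))$, so in the limit $H^s_{y,z}H^s_{x,y}=H^s_{x,z}$.

Finally, let $\theta_0$ be a H\"older exponent of the splitting. The map $(x,y)\mapsto T^{cc}_n$ is $\theta_0$-H\"older with constant $CL_0^n$, where $L_0$ is a fixed power of $\max\|Df^{\pm1}\|$. So, if two pairs are at distance $\epsilon$, their holonomies differ by at most
\[
CL_0^n\epsilon^{\theta_0}+C\|\nu/(\gamma\hat\gamma)\|_\infty^n
\]
for every $n$. Choosing $n$ with $L_0^n\asymp\epsilon^{-\theta_0/2}$ proves the H\"older continuity, with an exponent of the stated kind.
\end{proof}

\section{Weighted Bowen balls}\label{app:balls}
In this appendix $x_j=f^jx$, and the products $\rho_j,\nu_j,\gamma_j$ are evaluated at $x$. We identify points near $x_j$ with vectors of $T_{x_j}M$ by the exponential map. In these coordinates $f$ becomes a sequence of maps $f_j$, uniformly bounded in $C^2$, with $f_j(0)=0$ and $Df_j(0)=Df(x_j)$.

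\begin{proof}[Proof of Lemma \ref{lem:uballs}]
For $z\in Q_n(x,r)$ we have $d(f^jz,x_j)\le r_0(\min\rho)^{j-n}$, and for $z\in W^s_1(x)$ we have $d(f^jz,x_j)\le\nu_j$. Since $\log\rho$ and $\log J^u$ are H\"older, (1) follows.

To prove (2), let $z',z''\in W^u_3(z)\cap Q_n(x,r)$. We claim that $d_u(f^jz',f^jz'')\le4r\rho_j$ for $j\le n$. This holds as soon as $d_u(f^jz',f^jz'')\le10$, because then $d_u\le2d$. The latter bound is true for $j=0$. If $r_0$ is small, it follows for $j+1$ from the claim for $j$. Thus the image of $W^u_3(z)\cap Q_n(x,r)$ under $f^n$ has volume at most $C(r\rho_n)^u$. Changing variables and using (1) gives (2).

To prove (3), we construct points $w_j\in W^u(f^jz)\cap E^{cs}_{x_j}$, $0\le j\le n$, with $|w_j|\le r\rho_j/4$. The plaque $W^u_1(z)$ meets $E^{cs}_x$ at a point $w_0$ with $|w_0|\le r/4$ and $d_u(w_0,z)\le r$. Given $w_j$, the point $f_j(w_j)$ is within $C|w_j|^2$ of $Df(x_j)w_j\in E^{cs}_{x_{j+1}}$. So its unstable plaque meets this subspace at a point $w_{j+1}$ with
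\[
d_u(w_{j+1},f_j(w_j))\le C|w_j|^2,\qquad |w_{j+1}|\le\big(\|Df|_{E^{cs}_{x_j}}\|+Cr_0\big)|w_j|\le\rho(x_j)|w_j|,
\]
provided $r_0$ is small. Next, if $d_u(\zeta,w_{j+1})\le r\rho_{j+1}/4$, then by \eqref{eq:weight}
\[
d_u(f^{-1}\zeta,w_j)\le\hat\nu(x_j)(1+Cr_0)\,r\rho_{j+1}/4\le r\rho_j/4 .
\]
By backward induction, $f^{-n}W^u_{r\rho_n/4}(w_n)\subset W^u_1(z)\cap Q_n(x,r)$. By (1), this set has volume at least $C^{-1}v_n(x,r)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sballs}]
By the minimality of $n$ we have $r\le C\nu_n/\gamma_n$. So $r\rho_n\le C\nu_n\rho_n/\gamma_n$, which is exponentially small in $n$. This proves the last assertion.

Let $r\le\delta$ and $z\in Q_n(y,r)$. The plaque $W^s_1(z)$ is a graph of small slope over $E^s_x$. Its points $z'$ with $|\pi^sz'|\le r$ form a set of volume at least $C^{-1}r^s$, and they satisfy $d_s(z,z')\le C\delta$. We show that each of them belongs to $Q_n(x,Lr)$.

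Let $y_j,z_j,z'_j$ be the coordinates of the iterates of $y,z,z'$, and put
\[
a_j=z_j-y_j,\qquad e_j=z'_j-a_j=(z'_j-z_j)+y_j .
\]
By Lemma \ref{lem:uballs}(1) and the contraction of stable leaves, for $j\le n$,
\[
|a_j|\le Cr\rho_j,\qquad |y_j|+|e_j|\le C\delta\nu_j,\qquad |\pi^se_0|\le Cr .
\]
Let $\Xi=\max_{j\le n}|e_j|/(r\rho_j)$. It suffices to bound $\Xi$ uniformly. We have
\[
e_{j+1}=\big[f_j(a_j+e_j)-f_j(a_j)\big]-\big[f_j(y_j+a_j)-f_j(y_j)-f_j(a_j)+f_j(0)\big].
\]
Hence $e_{j+1}=Df(x_j)e_j+R_j$, where
\[
|R_j|\le C(|a_j|+|e_j|)|e_j|+C|y_j||a_j|\le C\delta(1+\Xi)\,r\nu_j\rho_j .
\]
We solve the stable component forward from time $0$:
\[
|\pi^se_j|\le Cr\nu_j+C\sum_{i<j}\frac{\nu_j}{\nu_{i+1}}|R_i|\le Cr+C\delta(1+\Xi)\,r\sum_{i<j}\rho_i .
\]
We solve the remaining component backward from time $n$, using $\nu_n/\gamma_n\le r$:
\[
|(\pi^c+\pi^u)e_j|\le C\frac{\gamma_j}{\gamma_n}\nu_n+C\sum_{i=j}^{n-1}\frac{\gamma_j}{\gamma_{i+1}}|R_i|\le Cr\gamma_j+C\delta(1+\Xi)\,r\gamma_j\sum_{i\ge0}\frac{\nu_i\rho_i}{\gamma_i}.
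\]
The last series is bounded because $\rho<\gamma/\nu$. Moreover, $\sum_{i<j}\rho_i\le C\rho_j$ and $\gamma_j\le\rho_j$. Therefore $\Xi\le C+C\delta\,\Xi$, with $C$ independent of $\delta$. For small $\delta$ this bounds $\Xi$, and $|z'_j|\le|a_j|+|e_j|\le Lr\rho_j$ for all $j\le n$.
\end{proof}

\end{document}
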